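\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[One-dimensional symmetry in a half space]{One-dimensional symmetry without growth conditions for the fractional semi-linear problem in a half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$(-\Delta)^s u=f(u)$$
in a half space with zero exterior data, and prove that every solution which is monotone in $x_n$ is a function of $x_n$ alone. This holds in every dimension, for every $0<s<1$ and every locally Lipschitz $f$. No growth condition is placed on $f$, and none on $u$ beyond the one needed to define the operator.

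The corresponding statement for the Laplacian is false. We show that it becomes true, again in every dimension, when $f\ge0$.

The fractional result follows from an estimate for the slope of the level sets whose constants do not depend on $f$. The main new tool is a corrector, which allows us to handle transition layers that are arbitrarily thin and arbitrarily numerous.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the classification of solutions to
\begin{equation}\label{main}
\begin{cases}
(-\Delta)^s u=f(u), & x\in\R^n_+,\\
u=0, & x\in\R^n\setminus\R^n_+,
\end{cases}
\end{equation}
where $\R^n_+=\{(x',x_n):x_n>0\}$, $n\ge2$, $0<s<1$ and $f\in C^{0,1}_{loc}([0,\infty))$. The operator is
$$
(-\Delta)^su(x)=C_{n,s}\,PV\int_{\R^n}\frac{u(x)-u(z)}{|x-z|^{n+2s}}\,dz,
$$
and it acts on the space
$$
\mathcal L_{2s}=\Big\{u\in L^1_{loc}\ \Big|\ \int_{\R^n}\frac{|u(x)|}{1+|x|^{n+2s}}\,dx<\infty\Big\}.
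$$
By a \emph{solution} we mean a nonnegative $u\in C(\R^n)\cap\mathcal L_{2s}$ which satisfies \eqref{main} in the sense of distributions. By interior regularity \cite{S}, $u$ is then of class $C^1$ in $\R^n_+$ and the equation holds pointwise. We call $u$ \emph{monotone} if it is nondecreasing in $x_n$.

The qualitative theory of such problems has two stages. One first proves that solutions are monotone, and then tries to deduce that they are \emph{one-dimensional}, that is, independent of $x'$. Our aim is to carry out the second stage for \eqref{main} with no additional hypothesis.

We first recall what is known for the local problem
\begin{equation}\label{local}
-\Delta u=f(u)\ \text{ in }\R^n_+,\qquad u=0\ \text{ on }\partial\R^n_+ .
\end{equation}
Berestycki, Caffarelli and Nirenberg \cite{BCN1,BCN2} proved that bounded positive solutions are one-dimensional if $f(\sup u)\le0$, if $n=2$, or if $n=3$ and $f(0)\ge0$. They conjectured that this is always so. For convex $f\ge0$ with $f(0)=0$ and $f\not\equiv0$, Chen, Lin and Zou \cite{CLZ} excluded bounded positive solutions, and Dupaigne, Sirakov and Souplet \cite{DSS} excluded monotone ones. Very recently, Li and Souplet \cite{LS} replaced convexity by the monotonicity of $f(t)/t$. Beuvin and Farina \cite{BF} showed that monotone solutions are one-dimensional when $n\le9$, $f\ge0$ and $\liminf_{t\to\infty}f(t)/t>0$. For unbounded solutions some restriction is unavoidable, because
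\begin{equation}\label{example}
u(x)=x_ne^{x_1}
\end{equation}
is a monotone solution of \eqref{local} with $f(t)=-t$.

For the nonlocal problem \eqref{main}, the first stage is well developed. After the work of Quaas and Xia \cite{QX} and of Fall and Weth \cite{FW} on particular nonlinearities, all bounded solutions were shown to be monotone in \cite{BDGQ1,BGQ}. Chen, Guo and Wu \cite{CGW} then obtained monotonicity, when $f(0)\ge0$, for solutions that are only bounded on each slab $\{0<x_n<\lambda\}$.

Much less is known about the second stage. Dipierro, Soave and Valdinoci \cite{DSV} treated bounded solutions for a special class of $f$. Barrios, Del Pezzo, Garc\'ia-Meli\'an and Quaas \cite{BDGQ2} proved that a bounded positive solution with $f(\sup u)=0$ is one-dimensional, and conjectured that the condition $f(\sup u)=0$ is superfluous. These proofs are based on sliding, and they use a zero of $f$ to which $u$ converges as $x_n\to\infty$.

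What happens for unbounded solutions, such as those admitted in \cite{CGW}? Our main result gives a complete answer. In contrast with \eqref{example}, the fractional problem has no exceptions.

\begin{theorem}\label{thm-main}
Let $n\ge2$, $0<s<1$ and $f\in C^{0,1}_{loc}([0,\infty))$. Then every monotone solution of \eqref{main} depends only on $x_n$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n$, $s$ and $f$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item[(i)] If $f(0)\ge0$, every nonnegative classical solution $u\in C^{1,1}_{loc}(\R^n_+)\cap\mathcal L_{2s}$ of \eqref{main} which is bounded on each slab is one-dimensional.
\item[(ii)] Every bounded solution is one-dimensional, as conjectured in \cite{BDGQ2}.
\item[(iii)] If $\liminf_{t\to\infty}|f(t)|>0$, every monotone solution is bounded and satisfies $f(\sup u)=0$.
\end{enumerate}
\end{corollary}

\begin{remark}
Unbounded monotone solutions are abundant. Let $v\in\mathcal L_{2s}(\R)$ be smooth on $(0,\infty)$, with $v'>0$ there, $v(\infty)=\infty$, and $v(t)=t_+^s$ for $t\le1$. Then $v(x_n)$ solves \eqref{main} with $f=((-\Delta)^sv)\circ v^{-1}\in C^1([0,\infty))$. Thus a solution may be a staircase whose steps steepen arbitrarily fast. In the proof we have no limit profile, no bound on the energy, and no uniform Harnack inequality for the linearized equation.
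\end{remark}

Our second result concerns $s=1$. It removes the restriction on the dimension from the theorem of \cite{BF} quoted above, and it needs none of the structural conditions in \cite{CLZ,DSS,LS}. By \eqref{example}, the sign condition cannot simply be dropped.

\begin{theorem}\label{thm-local}
Let $n\ge2$ and $0\le f\in C^{0,1}_{loc}([0,\infty))$. Then every monotone solution $u\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ of \eqref{local} depends only on $x_n$.
\end{theorem}

To describe the proof of Theorem \ref{thm-main}, we fix some notation. Put
$$
\cH=\R^n\times(0,\infty),\quad \Gamma=\R^n_+\times\{0\},\quad \cO=\cH\cup\Gamma,\quad a=1-2s,\quad dm=y^a\,dx\,dy .
$$
Let $u\not\equiv0$ be a monotone solution. Its Caffarelli--Silvestre extension \cite{CaS} is
$$
U(x,y)=\int_{\R^n}P(x-z,y)u(z)\,dz,\qquad P(x,y)=\frac{c_{n,s}\,y^{2s}}{|(x,y)|^{n+2s}} .
$$
We write $\nabla$ for the gradient in $(x,y)$ and $U_j=\partial_{x_j}U$, and we regard $\R^n$ as a subspace of $\R^{n+1}$. We shall see that $U_n>0$ in $\cO$, so we may define
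$$
g=|\nabla_xU|,\qquad \nu=\frac{\nabla_xU}{g},\qquad d\mu=g^2\,dm .
$$
A \emph{test function} is a bounded, locally Lipschitz function on $\cH$ which vanishes outside a compact subset of $\cO$ and has gradient in $L^2(dm)$.

We must show that $\nu_n\equiv1$. The function $\nu_n$ satisfies an equation like that of the last component of the normal to a minimal graph. This suggests an analogue of the gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM}, and our barrier is modelled on Korevaar's proof of that estimate \cite{K}. For nonlocal minimal graphs, a gradient estimate is due to Cabr\'e and Cozzi \cite{CC}.

The derivatives of the barrier along the level sets can be treated as in the geometric case. Its derivative across them produces a term involving $\partial_\nu\log g$, over which we have no control. Away from $\{y=0\}$ this does no harm, because the Poisson kernel gives bounds that are independent of $f$. Near $\{y=0\}$ we use the following theorem. It says that, as seen by the measure $\mu$, the unit field $\nu$ is almost the gradient of a \emph{small} function.

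\begin{theorem}[Corrector]\label{thm-corr}
There are $\kappa\in(0,1)$ and $C>0$, depending only on $n$ and $s$, with the following property. For every monotone solution $u\not\equiv0$ and every $0<h\le1$ there is a locally Lipschitz function $\Theta$ on $\cH$ such that
$$
|\Theta|\le Ch^\kappa,\qquad |\nabla\Theta|\le C(1+|\nabla\nu|),
$$
and
\begin{equation}\label{corr}
\int\xi^2|\nabla\Theta-\nu|^2\,d\mu\le Ch^{2\kappa}\int\big(\xi^2+|\nabla\xi|^2\big)\,d\mu
\end{equation}
for every test function $\xi$ vanishing outside $B_1\times(0,h)$.
\end{theorem}

\begin{remark}
The measure $\mu$ can concentrate near $\{y=0\}$ only above points $x$ where $U_n(x,y)$ grows quickly as $y$ decreases. Up to errors controlled by the derivatives of $\nu$, such points form a set that meets every transversal curve in small length. The function $\Theta$ is assembled from the width functions of these sets, a device due to Alberti, Cs\"ornyei and Preiss \cite{ACP} (see also \cite{AM}).
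\end{remark}

The paper is arranged as follows. Section 2 collects estimates and identities for the extension. Theorem \ref{thm-corr} is proved in Section 3. In Section 4 we combine it with a De Giorgi type iteration to obtain Theorem \ref{thm-main} and Corollary \ref{cor}. Theorem \ref{thm-local} is proved in Section 5.

\section{The extension problem}

In Sections 2--4, $u\not\equiv0$ is a monotone solution of \eqref{main}, and $V=U_n$. The letters $C,c$ denote positive constants which may change from line to line.

The function $U$ is continuous in $\overline{\cH}$ and smooth in $\cH$, where $\dv(y^a\nabla U)=0$. Both $\nabla_xU$ and $y^aU_y$ are continuous in $\cO$, and $-y^aU_y=d_sf(u)$ on $\Gamma$ with a constant $d_s>0$; see \cite{CaS,CS}. Hence
\begin{equation}\label{weak}
\int\nabla U\cdot\nabla\varphi\,dm=d_s\int_\Gamma f(u)\varphi\,dx
\end{equation}
for every test function $\varphi$. Differentiating the kernel, we also find
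\begin{equation}\label{M}
g+y|\nabla\nabla_xU|\le C\cM,\qquad\text{where }\ \cM(x,y):=\int_{\R^n}\frac{y^{2s}u(z)\,dz}{|(x-z,y)|^{n+2s+1}} .
\end{equation}

\begin{lemma}\label{lem-kernel}
The following estimates hold with $C=C(n,s)$.

{\rm(i)} If $u$ is nondecreasing in the direction of a unit vector $e$ with $b:=e\cdot e_n>0$, then
\begin{equation}\label{cone}
\cM\le Cb^{-n-3}\Big(1+\frac{x_n^+}{y}\Big)^{n+3}\partial_eU\quad\text{in }\cH .
\end{equation}

{\rm(ii)} We have $V>0$ in $\cH$, and
\begin{gather}
y|\nabla V|+y^2|\nabla^2V|\le CV,\qquad V(\bar x,y)\le\Big(1+\frac{|x-\bar x|}y\Big)^{n+2}V(x,y),\label{harnack}\\
\int_{B_{2\ell}(\bar x)}V(x,y)\,dx\le C\ell^nV(\bar x,\ell)\qquad\text{for }0<y\le\ell.\label{mean}
\end{gather}
\end{lemma}

\begin{proof}
(i) On each line parallel to $e$, the function $u$ is continuous, monotone, and $C^1$ except at one point. So $u(z)=\int_0^\infty\partial_eu(z-te)\,dt$. An integration by parts against a cut-off function shows that $\partial_eU$ is the Poisson integral of $\partial_eu\ge0$. Writing $d(t)=|(x-z-te,y)|$, we have
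$$
\cM(x,y)=\int_{\R^n_+}\partial_eu(z)\int_0^\infty\frac{y^{2s}\,dt}{d(t)^{n+2s+1}}\,dz .
$$
For $z_n>0$ we have $d(t)\ge\max\{y,\,bt-x_n^+\}$. Thus $bt\le(1+x_n^+/y)d(t)$, and
$$
d(0)+t\le d(t)+2t\le3b^{-1}(1+x_n^+/y)\,d(t).
$$
Integrating in $t$ gives \eqref{cone}.

(ii) Since $V$ is the Poisson integral of $\partial_nu\ge0$, and $\partial_nu\not\equiv0$, it is positive and it suffices to check the inequalities for $P(\cdot-z,\cdot)$. For \eqref{harnack} this is immediate. For \eqref{mean}, use $\int P(x-z,y)\,dx=1$ if $|z-\bar x|\le4\ell$, and $P(x-z,y)\le CP(\bar x-z,\ell)$ otherwise.
\end{proof}

The next lemma is qualitative. None of the constants in its proof enters the later estimates.

\begin{lemma}\label{lem-reg}
The functions $\nabla U_1,\dots,\nabla U_n$ belong to $L^2_{loc}(\cO,dm)$, and there is $q\in L^\infty_{loc}(\Gamma)$ such that
\begin{equation}\label{lin}
\int\nabla U_j\cdot\nabla\varphi\,dm=\int_\Gamma q\,U_j\varphi\,dx,\qquad j=1,\dots,n,
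\end{equation}
for all test functions $\varphi$. Moreover, $V>0$ in $\cO$, and
\begin{equation}\label{edge}
\int_{\{|x|<2,\ 0<y<x_n<r\}}|\nabla_{x'}U|^2\,dm=o(r^2)\quad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(\R^{n+1})$. As $U$ is continuous and vanishes on $\overline\cH\setminus\cO$, we may take $\varphi=(U-\varepsilon)_+\eta^2$ in \eqref{weak}. Letting $\varepsilon\to0$, we see that $\nabla U\in L^2(dm)$ on bounded subsets of $\cH$.

For $j<n$, a difference quotient $W$ of $U$ in the direction $e_j$ also vanishes on $\overline\cH\setminus\cO$. Test its equation with $\operatorname{sgn}(W)(|W|-\varepsilon)_+\eta^2$ and let $\varepsilon\to0$. Since $f$ is locally Lipschitz, we obtain
$$
\int|\nabla(W\eta)|^2dm\le\int W^2|\nabla\eta|^2dm+C\int_\Gamma(W\eta)^2dx .
$$
The last term is absorbed by means of the trace inequality $\int_\Gamma\xi^2dx\le\varepsilon\int|\nabla\xi|^2dm+C_\varepsilon\int\xi^2dm$. So $\nabla U_j\in L^2(dm)$ on bounded sets. The same argument applies to $j=n$ on compact subsets of $\cO$. Passing to the limit in the equation for $W$ gives \eqref{lin} with $q=d_sf'(u)$, where $f'$ is set to $0$ wherever it does not exist.

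Nonnegative solutions of \eqref{lin} with bounded $q$ satisfy the Harnack inequality up to $\Gamma$ \cite{CS,TX}. Hence $V>0$ on $\Gamma$. Finally, for $j<n$ the function $U_j$ vanishes on $\{y=0,\ x_n<0\}$. The Poincar\'e inequality in the variables $(x_n,y)$ on $K_r=\{|x'|<2,\ |x_n|<r,\ 0<y<r\}$ therefore gives
$$
\int_{K_r}U_j^2\,dm\le Cr^2\int_{K_r}|\nabla U_j|^2dm=o(r^2).\qedhere
$$
\end{proof}

We now derive the identities for $\nu$. Let $\partial_\nu=\nu\cdot\nabla_x$ and $\nabla_T=\nabla_x-\nu\,\partial_\nu$. Since the Hessian of $U$ is symmetric, $\nabla_xg=\partial_\nu(g\nu)$, and so
\begin{equation}\label{tang}
\nabla_T\log g=\partial_\nu\nu .
\end{equation}
The next lemma is of a familiar type. Eliminating $f$ by taking quotients of derivatives goes back to \cite{BCN2}, and \eqref{stab} is a variant of the inequality of Sternberg and Zumbrun \cite{SZ}, used for the extension problem in \cite{SV}.

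\begin{lemma}\label{lem-nu}
For all test functions $\varphi$ and $\xi$,
\begin{gather}
\int\nabla\nu_n\cdot\nabla\varphi\,d\mu=\int\nu_n|\nabla\nu|^2\varphi\,d\mu,\label{jacobi}\\
\int\xi^2\Big(|\nabla\nu|^2+\frac12|\nabla\log\nu_n|^2\Big)d\mu\le2\int|\nabla\xi|^2d\mu .\label{stab}
\end{gather}
More generally, let $\alpha'\ge0$ be such that $\omega=\nu_n-\alpha'>0$ in $\cO$, and let $\phi\ge0$ be smooth and nonincreasing. Then
\begin{equation}\label{stab2}
\int\phi(\nu_n)\xi^2\Big(\frac{\nu_n}{\omega}|\nabla\nu|^2+\frac12|\nabla\log\omega|^2\Big)d\mu\le2\int\phi(\nu_n)|\nabla\xi|^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Test the equation for $U_n$ with $g\varphi$, and subtract the sum over $j$ of the equations for $U_j$ tested with $\nu_jU_n\varphi$. The boundary terms cancel. Since $\sum_j\nu_j\nabla U_j=\nabla g$ and $\sum_j\nabla U_j\cdot\nabla\nu_j=g|\nabla\nu|^2$, what remains is \eqref{jacobi}. Taking $\varphi=\phi(\nu_n)\xi^2/\omega$, discarding the term with $\phi'\le0$ and using Young's inequality, we get \eqref{stab2}. The choice $\phi=1$, $\alpha'=0$ gives \eqref{stab}.
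\end{proof}

\section{The corrector}

In this section all constants depend only on $n$ and $s$. We put
$$
\beta=\frac{1-s}2,\qquad\text{so that}\qquad a-2\beta=-s>-1 .
$$
We first construct a corrector for a fixed unit vector $e\in\R^n$, and then patch these together. Let $\nabla^\perp$ denote the component of $\nabla_x$ orthogonal to $e$.

\begin{lemma}\label{lem-e}
There are constants $p,L_0,C$ such that the following holds for $L\ge L_0$ and $0<h\le1$. Let
$$
S_e=\Big\{(x,y)\in\cH:\ y|\nabla^\perp V|\ge\frac{V}{2L^2}\Big\}.
$$
There is a Lipschitz function $\Theta_e$ on $\R^n$ with $0\le\Theta_e\le CL^ph^\beta$ and $|\nabla\Theta_e|\le2$, such that
\begin{equation}\label{corr-e}
\begin{aligned}
\int\xi^2|\nabla\Theta_e-e|^2V^2dm\le{}&\frac2{L^2}\int\xi^2V^2dm\\
&+CL^p\int\big(y^2|\nabla\xi|^2+\xi^2\one_{S_e}\big)y^{-2\beta}V^2dm
\end{aligned}
\end{equation}
for every locally Lipschitz $\xi$ on $\cH$ vanishing outside $B_1\times(0,h)$.
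\end{lemma}

\begin{proof}
We say that a point $(x,y)\in\cH$ is \emph{flat} if
$$
\bar y\,|\nabla^\perp\log V(\bar x,\bar y)|<L^{-2}\qquad\text{whenever }|\bar x-x|\le3Ly\text{ and }y/L\le\bar y\le y .
$$
The flat points form an open set. Let $E$ be the set of $x\in B_1$ for which there are $0<y<t<h$ such that
\begin{equation}\label{defE}
\text{all points of }\{x\}\times[y,t]\text{ are flat}\qquad\text{and}\qquad V(x,y)>y^{-\beta}V(x,t).
\end{equation}
This set is open as well. By a \emph{curve} we mean a Lipschitz map $\gamma:\R\to\R^n$ with $\gamma(\zeta)\cdot e=\zeta$ and $|\gamma'-e|\le L$. The proof has four steps.

\medskip
\emph{Step 1.} We show that every curve satisfies
\begin{equation}\label{width}
|\{\zeta:\gamma(\zeta)\in E\}|\le CL^{2n+4}h^\beta .
\end{equation}

Let $N\ge2$ be an integer, to be fixed below, and let $L_0=N^2$. The intervals of generation $j\ge0$ are obtained by dividing $[-1,1)$ into half-open intervals of length $N^{-j}$. For such an interval $I$, with midpoint $\zeta_I$, put $V_I=V(\gamma(\zeta_I),|I|)$. Call $I$ flat if $(\gamma(\zeta),t)$ is flat for some $\zeta\in I$ and some $t\in[|I|,N|I|]$. We claim that the $N$ children $J$ of a flat interval $I$ satisfy
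\begin{equation}\label{children}
\sum_J|J|\,V_J\le C_0|I|\,V_I,
\end{equation}
where $C_0$ does not depend on $N$ or $L$.

Write $\ell=|I|$. Since $L\ge N^2$, flatness gives
$$
|\nabla^\perp\log V(\cdot,\ell/N)|\le\frac{N}{L^2\ell}\quad\text{in }B_{2L\ell}(\gamma(\zeta_I)).
$$
Let $Z_J$ be the set of $x$ such that $x\cdot e\in J$ and the component of $x-\gamma(\zeta_I)$ orthogonal to $e$ has length less than $\ell$. A point $x\in Z_J$ can be reached from $\gamma(\zeta_J)$, within the ball above, along two segments. The first is orthogonal to $e$ and has length at most $L\ell$, so $\log V(\cdot,\ell/N)$ changes along it by at most $N/L\le1$. The second is parallel to $e$ and has length at most $\ell/N$, so the change along it is at most $C$, by \eqref{harnack}. Hence $V_J\le CV(x,\ell/N)$ in $Z_J$. The cylinders $Z_J$ are disjoint, have measure $c\ell^{n-1}|J|$, and lie in $B_{2\ell}(\gamma(\zeta_I))$. Thus \eqref{children} follows from \eqref{mean}. We now fix $N$ so that $C_0\le N^{\beta/2}$.

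Suppose $\gamma(\zeta)\in E$, and let $y<t$ be as in \eqref{defE}. Choose $i\le j$ with
$$
N^{-i}\le t<N^{1-i},\qquad N^{-j}\le y<N^{1-j},
$$
and let $I\supset J$ be the intervals of generations $i$ and $j$ containing $\zeta$. Then $N^{-i}<h$, and all the intervals from $I$ down to $J$ are flat. By \eqref{defE} and \eqref{harnack},
\begin{equation}\label{big}
V_J\ge cL^{-2n-4}N^{\beta j}V_I .
\end{equation}

Now fix $I$ and $j$. Iterating \eqref{children}, we see that the sum of $|J|V_J$, over all $J$ of generation $j$ joined to $I$ by flat intervals, is at most $N^{\beta(j-i)/2}|I|V_I$. Those $J$ which also satisfy \eqref{big} therefore have total length at most $CL^{2n+4}N^{-\beta(i+j)/2}|I|$. Summing over the $I$ of generation $i$, then over $j\ge i$, and then over the $i$ with $N^{-i}<h$, we arrive at \eqref{width}.

\medskip
\emph{Step 2.} Following \cite{ACP,AM}, define
$$
\Theta_e(x)=\sup\big\{|\{\zeta\le b:\gamma(\zeta)\in E\}|-r\big\},
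$$
where the supremum is taken over all curves $\gamma$ and all $b\in\R$, $r\ge0$ with $\gamma(b)=x+re$. By \eqref{width}, $0\le\Theta_e\le CL^{2n+4}h^\beta$.

If $v\perp e$, a curve can be continued after time $b$ by the segment with displacement $v+|v|e/L$. This shows that $|\Theta_e(x+v)-\Theta_e(x)|\le|v|/L$.

Next let $t>0$. A competitor for $x+te$ is a competitor for $x$ with $r+t$ in place of $r$. So $\Theta_e(x+te)\le\Theta_e(x)+t$. Conversely, take a competitor for $x$. If $r\ge t$, it is a competitor for $x+te$ whose value is larger by $t$. If $r<t$, continue it along a straight line to $x+te$. Its value does not decrease, and it increases by $t$ if the segment $[x,x+te]$ lies in $E$.

Hence $0\le\partial_e\Theta_e\le1$, with $\partial_e\Theta_e=1$ in $E$. Consequently $|\nabla\Theta_e|\le2$ and
\begin{equation}\label{gradTheta}
|\nabla\Theta_e-e|\le L^{-1}+\one_{\R^n\setminus E}\quad\text{a.e.}
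\end{equation}

\medskip
\emph{Step 3.} We estimate the integral of $\xi^2V^2$ over $\{x\notin E\}$. Let $\mathcal N$ be the set of $(x,t)$ such that $(x,t')$ is not flat for some $t'\in[t/2,t]$.

Fix $x\in B_1\setminus E$ and $0<y<h$. Let $T$ be the smallest $t\ge y$ such that $t=h$ or $(x,t)$ is not flat. By the definition of $E$ and by \eqref{harnack},
$$
V(x,y)\le Cy^{-\beta}V(x,t)\qquad\text{for }y\le t\le2T .
$$
Also,
$$
|\xi(x,y)|\le\int_y^{2T}|\partial_t\xi(x,t)|\,dt+\frac1T\int_T^{2T}|\xi(x,t)|\,dt .
$$
In the last integral, either $\xi=0$ (if $T=h$) or $(x,t)\in\mathcal N$. It follows that
$$
(|\xi|V)(x,y)\le Cy^{-\beta}\int_y^\infty\Big(|\nabla\xi|+\frac{|\xi|}t\one_{\mathcal N}\Big)V(x,t)\,dt .
$$
Since $a-2\beta>-1$, we have Hardy's inequality
$$
\int_0^\infty y^{a-2\beta}\Big(\int_y^\infty F\,dt\Big)^2dy\le C\int_0^\infty t^{a+2-2\beta}F^2\,dt .
$$
Therefore
\begin{equation}\label{offE}
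\int_{\{x\notin E\}}\xi^2V^2dm\le C\int\big(y^2|\nabla\xi|^2+\xi^2\one_{\mathcal N}\big)y^{-2\beta}V^2dm .
\end{equation}

\medskip
\emph{Step 4.} It remains to replace $\mathcal N$ by $S_e$. Divide $\cH$ into Whitney cubes $W=K\times[\ell,2\ell)$, where $K$ is a dyadic cube of side $\ell$ and center $x_K$. If $W$ meets $\mathcal N$, there is a point $(\bar x,\bar y)$ with
$$
|\bar x-x_K|\le CL\ell,\qquad\frac{\ell}{2L}\le\bar y\le2\ell,\qquad\bar y|\nabla^\perp\log V(\bar x,\bar y)|\ge L^{-2}.
$$
By \eqref{harnack}, $|\nabla(y\nabla^\perp\log V)|\le C/y$. So $S_e$ contains the ball $B$ of radius $c\ell L^{-3}$ centered at this point. Both $W$ and $B$ lie in the convex set $W^*=B_{CL\ell}(x_K)\times(\ell/(4L),4\ell)$, and the Poincar\'e inequality in $W^*$ gives
$$
\int_W\xi^2\,dx\,dy\le CL^C\Big(\ell^2\int_{W^*}|\nabla\xi|^2dx\,dy+\int_B\xi^2\,dx\,dy\Big).
$$
On $W^*$, both $y$ and $V$ vary by a factor of at most $CL^C$, and no point lies in more than $CL^C$ of the sets $W^*$. Summing over $W$, we obtain
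$$
\int_{\mathcal N}\xi^2y^{-2\beta}V^2dm\le CL^C\int\big(y^2|\nabla\xi|^2+\xi^2\one_{S_e}\big)y^{-2\beta}V^2dm .
$$
Together with \eqref{gradTheta} and \eqref{offE}, this proves \eqref{corr-e} for a suitable $p\ge2n+4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-corr}]
Let $\kappa=\beta/(p+3)$ and $L=h^{-\kappa}$. If $L<L_0$ we may take $\Theta=0$, so assume $L\ge L_0$.

Let $c_1>0$ be a small constant. Choose finitely many unit vectors $e^i$ and smooth functions $\chi_i\ge0$ on the unit sphere, supported within distance $c_1L^{-2}$ of $e^i$, such that $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le CL^4$. Define
$$
\Theta=\sum_i\chi_i(\nu)^2\,\Theta_{e^i}.
$$
Since $L^{p+2}h^\beta=h^\kappa$, the pointwise bounds of the theorem hold, and
\begin{equation}\label{patch}
|\nabla\Theta-\nu|^2\le C\sum_i\chi_i(\nu)^2|\nabla\Theta_{e^i}-e^i|^2+Ch^{2\kappa}(1+|\nabla\nu|^2).
\end{equation}

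Put $\mathcal K=|\nabla\nu|+|\nabla\log\nu_n|$. As $V=g\nu_n$, \eqref{tang} gives $|\nabla_T\log V|\le\mathcal K$. At a point of $S_{e^i}$ where $\chi_i(\nu)\ne0$, we deduce from \eqref{harnack} that
$$
\frac1{2L^2}\le y|\nabla_T\log V|+C|\nu-e^i|\le y\mathcal K+\frac{Cc_1}{L^2}.
$$
We fix $c_1$ so that $Cc_1\le1/4$. Then $1\le4L^2y\mathcal K$ at such points.

Now apply \eqref{corr-e} with $e=e^i$ to the function $\xi\chi_i(\nu)/\nu_n$, and sum over $i$. Since $V^2dm=\nu_n^2\,d\mu$, we obtain
\begin{align*}
\sum_i\int\xi^2\chi_i(\nu)^2|\nabla\Theta_{e^i}-e^i|^2d\mu\le{}&\frac2{L^2}\int\xi^2d\mu\\
&+CL^{p+4}h^{2-2\beta}\int\big(|\nabla\xi|^2+\xi^2\mathcal K^2\big)d\mu .
\end{align*}
Here $L^{-2}=h^{2\kappa}$ and $L^{p+4}h^{2-2\beta}\le L^{2p+4}h^{2\beta}=h^{2\kappa}$. In view of \eqref{patch} and \eqref{stab}, this gives \eqref{corr}.
\end{proof}

\section{One-dimensional symmetry}

\begin{proof}[Proof of Theorem \ref{thm-main}]
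We may assume $u\not\equiv0$. Let $\alpha=\inf_{\cH}\nu_n\in[0,1]$. If $\alpha=1$, then $\nabla_{x'}U\equiv0$ and we are done. Suppose that $\alpha<1$. From now on, constants may depend on $n$, $s$ and $\alpha$, but not otherwise on $u$ or $f$. We reach a contradiction in five steps.

\medskip
\emph{Step 1. The function $\nu_n$ can approach $\alpha$ only near $\Gamma$.}

Write $\alpha=\cos\theta^*$ with $0<\theta^*\le\pi/2$. At a given point $X\in\cH$ we have $\nu=\sin\theta\,e'+\cos\theta\,e_n$, where $e'\perp e_n$ is a unit vector and $0\le\theta\le\theta^*$. The constant vector $e=-\cos\theta^*\,e'+\sin\theta^*\,e_n$ satisfies $e\cdot\nu\ge0$ throughout $\cH$, so $u$ is nondecreasing in the direction $e$. At $X$,
$$
\partial_eU=g\sin(\theta^*-\theta)\le g\,\frac{\nu_n-\alpha}{\sin(\theta^*/2)} .
$$
Comparing with \eqref{M} and \eqref{cone}, we find a constant $c_0\in(0,1-\alpha)$ such that
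\begin{equation}\label{gap}
\nu_n-\alpha\ge c_0\ \text{ if }y\ge x_n,\qquad\nu_n-\alpha\ge c_0\Big(\frac y{x_n}\Big)^{n+3}\ \text{ if }y<x_n .
\end{equation}

\medskip
\emph{Step 2. The barrier.}

With $\kappa$ as in Theorem \ref{thm-corr}, put
$$
M_0=(n+1)(2n+7)+3,\qquad M=2M_0+2n+2,\qquad k=\frac{3M+6}\kappa .
$$
Let $\Lambda\ge2$ be a large constant, to be fixed in Step 3. Consider parameters
$$
0<\lambda\le\frac{c_0}{2(1+\Lambda^2)^2},\qquad0<\delta<1,\qquad0\le\sigma\le\frac12 .
$$
No constant below depends on $\lambda$, $\delta$ or $\sigma$. Define
$$
\omega=\nu_n-(1-\delta)\alpha,\qquad w=\sqrt{\omega/\lambda},
$$
$$
\rho=1-\sigma-|x|^2-\Lambda x_n,\qquad\psi=\psi_\sigma=(\rho-w)_+ .
$$
Note that $0<\delta\nu_n\le\omega\le\nu_n$ in $\cO$. Since $\rho\le1+\Lambda^2$, we have $\nu_n<\alpha+c_0/2$ wherever $\psi>0$. By \eqref{gap}, it follows that
\begin{equation}\label{supp}
y<x_n,\quad|x|<1,\quad\psi+w=\rho\le1,\quad c_0y^{n+3}\le\omega\le\lambda\qquad\text{in }\{\psi>0\}.
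\end{equation}
Replacing $\varphi$ by $\varphi/(2\lambda w)$ in \eqref{jacobi}, we obtain
\begin{equation}\label{eqw}
\int\nabla w\cdot\nabla\varphi\,d\mu=\int Q\varphi\,d\mu,\qquad Q:=\frac{w\,\nu_n}{2\omega}|\nabla\nu|^2+\frac{|\nabla w|^2}w .
\end{equation}
In $\{\psi>0\}$ we have
\begin{equation}\label{Qbounds}
|\nabla w|^2\le Q,\qquad w|\nabla\nu|^2\le2Q,\qquad\nu_n^2|\nabla\nu|^2+|\nabla\nu_n|^2\le6\lambda Q .
\end{equation}

The set $\{\psi>0\}$ may reach the edge $\{x_n=y=0\}$. Let us check that this is harmless. In $\mathcal D=\{|x|<2,\ \nu_n<\alpha+c_0\}$ we have $y<x_n$ and $g\le C|\nabla_{x'}U|$. Let $\eta_r(x_n)$ be a cut-off function equal to $0$ for $x_n\le r/2$ and to $1$ for $x_n\ge r$, with $|\eta_r'|\le C/r$. By \eqref{edge}, $\mu(\mathcal D)<\infty$ and
$$
\int_{\mathcal D}|\nabla\eta_r|^2d\mu\to0\quad\text{as }r\to0 .
$$
In \eqref{stab2}, take $\phi=1$ on $[0,\alpha+c_0/2]$ and $\phi=0$ on $[\alpha+c_0,1]$. Take for $\xi$ the product of $\eta_r$ and a fixed cut-off function, supported in $\{|x|<2\}$ and equal to $1$ on $B_1\times(0,1)$. Letting $r\to0$, we see that $Q$ and $|\nabla\nu|^2$ are $\mu$-integrable on $\{\psi>0\}$.

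Hence \eqref{eqw}, \eqref{stab} and \eqref{corr} extend from test functions to bounded, locally Lipschitz functions which vanish outside $\{\psi>0\}$ and have gradient in $L^2(d\mu)$: one multiplies by $\eta_r$ and lets $r\to0$. All the functions used in Steps 3 and 4 are of this kind.

The purpose of these two steps is to prove that
\begin{equation}\label{key}
\int\psi^k\,d\mu\le C\int_{\{\psi>0\}}y^M\,d\mu .
\end{equation}

\medskip
\emph{Step 3. The tangential term.}

Let $Y=\nabla_T\rho$. For large $\Lambda$ we have, in $\{\psi>0\}$,
$$
|Y|\ge\Lambda\sqrt{1-(\alpha+c_0)^2}-2\ge c\Lambda,\qquad|\nabla\rho|\le2\Lambda .
$$
In the same set $\nabla\psi=Y+(\partial_\nu\rho)\nu-\nabla w$, and therefore
$$
\nabla w\cdot\nabla\psi=-|\nabla w-Y|^2+Y\cdot\nabla\psi+\partial_\nu\rho\,\partial_\nu w .
$$
Taking $\varphi=\psi^k$ in \eqref{eqw}, we obtain $I=I_1+I_2$, where
$$
I=\int\big(k\psi^{k-1}|\nabla w-Y|^2+\psi^kQ\big)d\mu<\infty,
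$$
$$
I_1=\int Y\cdot\nabla\psi^k\,d\mu,\qquad I_2=k\int\psi^{k-1}\partial_\nu\rho\,\partial_\nu w\,d\mu .
$$
In the rest of this step, constants do not depend on $\Lambda$. Since $\psi\le\rho$ and $w\le\rho$ in $\{\psi>0\}$,
\begin{equation}\label{lower}
I\ge\int\frac{\psi^k}\rho\big(|\nabla w-Y|^2+|\nabla w|^2\big)d\mu\ge c\int\frac{\psi^k}\rho\big(\Lambda^2+|\nabla w|^2\big)d\mu .
\end{equation}

The function $\xi=\psi^{k/2+1}(\psi+w)^{-1/2}$ satisfies $|\nabla\xi|^2\le C\psi^k\rho^{-1}(\Lambda^2+|\nabla w|^2)$. Moreover, $\rho\le2w+\psi^2/\rho$ in $\{\psi>0\}$. Hence \eqref{Qbounds}, \eqref{stab} and \eqref{lower} give
\begin{equation}\label{curv}
\int\psi^k\rho\,|\nabla\nu|^2d\mu\le4\int\psi^kQ\,d\mu+\int\xi^2|\nabla\nu|^2d\mu\le CI .
\end{equation}

By \eqref{tang},
$$
g^{-2}\dv_x(g^2Y)=-2(n-1)+\nabla\rho\cdot\partial_\nu\nu-\partial_\nu\rho\,\dv_x\nu .
$$
Recall that $\nabla\rho=-2x-\Lambda e_n$ and $\lambda\Lambda^2\le1$. By \eqref{Qbounds}, the absolute value of this expression in $\{\psi>0\}$ is at most
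$$
C(1+|\nabla\nu|)+C\Lambda\big(|\nabla\nu_n|+\nu_n|\nabla\nu|\big)\le C\big(1+|\nabla\nu|+\sqrt Q\big).
$$
We integrate by parts in $x$ for each fixed $y$, and then use \eqref{lower} and \eqref{curv}:
$$
|I_1|\le C\Big(\int\frac{\psi^k}\rho\,d\mu\Big)^{1/2}\Big(\int\psi^k\rho\,\big(1+|\nabla\nu|^2+Q\big)d\mu\Big)^{1/2}\le\frac C\Lambda\,I .
$$
We now fix $\Lambda$ so large that $|I_1|\le I/4$.

\medskip
\emph{Step 4. The normal term.}

We use a different corrector for each dyadic size of $\psi$. Let $t$ run through $1,\frac12,\frac14,\dots$. Choose smooth functions $\zeta_t\ge0$ supported in $[t/2,2t]$, with $|\zeta_t'|\le C/t$ and $\sum_t\zeta_t^2=1$ on $(0,1]$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\varepsilon\in(0,1)$ to be chosen, put
$$
h_t=(\varepsilon t^3)^{1/\kappa},\qquad\xi_t=\zeta_t(\psi)\chi(y/h_t),\qquad b_t=k\psi^{k-1}\xi_t^2\,\partial_\nu\rho,
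$$
$$
A_t=\{t/2\le\psi\le2t\},\qquad\cR=\big\{\psi>0,\ 2y\ge(\varepsilon\psi^3/8)^{1/\kappa}\big\}.
$$
In $A_t\setminus\cR$ we have $y<h_t/2$. So $\sum_t\xi_t^2=1$ in $\{\psi>0\}\setminus\cR$. As $|\partial_\nu w|\le|\nabla w-Y|$, Young's inequality yields
\begin{equation}\label{I2}
I_2\le\sum_t\int b_t\,\partial_\nu w\,d\mu+\frac I4+C\int_{\cR}\psi^{k-1}d\mu .
\end{equation}

Let $\Theta_t$ be given by Theorem \ref{thm-corr} with $h=h_t$. Taking $\varphi=b_t\Theta_t$ in \eqref{eqw}, we get
\begin{equation}\label{flux}
\int b_t\,\partial_\nu w\,d\mu=\int b_t(\nu-\nabla\Theta_t)\cdot\nabla w\,d\mu+\int\Theta_t\big(b_tQ-\nabla b_t\cdot\nabla w\big)d\mu .
\end{equation}
Set
$$
F_t=t^{-2}\int_{A_t}(1+Q)\,d\mu+h_t^{-2}\mu(A_t\cap\cR).
$$
By \eqref{Qbounds} and \eqref{stab},
$$
\int\big(\xi_t^2+|\nabla\xi_t|^2+\xi_t^2|\nabla\nu|^2\big)d\mu+\int_{A_t}\big(Q+|\nabla w|^2\big)d\mu\le CF_t .
$$
It follows that $\int|\nabla b_t|^2d\mu\le Ct^{2k-2}F_t$. Also $|b_t|\le Ct^{k-1}\xi_t$. We apply the Cauchy--Schwarz inequality and Theorem \ref{thm-corr} in \eqref{flux}, and find
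\begin{align*}
\Big|\int b_t\,\partial_\nu w\,d\mu\Big|&\le Ch_t^\kappa t^{k-1}F_t=C\varepsilon t^{k+2}F_t\\
&\le C\varepsilon\int_{A_t}\psi^k(1+Q)\,d\mu+C_\varepsilon\int_{A_t\cap\cR}\psi^{k-6/\kappa}d\mu ,
\end{align*}
with $C$ independent of $\varepsilon$ and $t$.

The sets $A_t$ have bounded overlap, and $\int\psi^k(1+Q)\,d\mu\le CI$ by \eqref{lower}. So we can fix $\varepsilon$ in such a way that \eqref{I2} becomes
$$
I_2\le\frac I2+C\int_{\cR}\psi^{k-6/\kappa}d\mu .
$$
In $\cR$ we have $\psi^{k-6/\kappa}=\psi^{3M/\kappa}\le Cy^M$. Since $I=I_1+I_2$ and $|I_1|\le I/4$, this proves \eqref{key}.

\medskip
\emph{Step 5. Iteration on the height of the support.}

Let $V_0=V(0,1)$. By \eqref{cone}, $\cM(0,1)\le CV_0$. For $|x|\le2$ and $0<y\le2$, a comparison of kernels gives $\cM(x,y)\le Cy^{-n-1}\cM(0,1)$ and $V(x,y)\ge cy^{2s}V_0$. By \eqref{M}, we have in this region
\begin{equation}\label{poly}
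cy^3V_0^2\le y^ag^2\le Cy^{-2n-3}V_0^2,\qquad|\nabla\nu|\le Cy^{-n-4}.
\end{equation}
Define
$$
H(\sigma)=\sup\{y:\psi_\sigma(x,y)>0\text{ for some }x\},
$$
with $H(\sigma)=0$ if $\psi_\sigma\equiv0$. By \eqref{key} and \eqref{poly},
\begin{equation}\label{up}
\int\psi_\sigma^k\,d\mu\le CV_0^2H(\sigma)^{2M_0}.
\end{equation}

Let $0\le\sigma<\sigma+d\le\frac12$, and suppose that $\psi_{\sigma+d}(X_0)>0$ at some $X_0=(x_0,y_0)$. Then $\psi_\sigma(X_0)>d$, and $\lambda\ge c_0y_0^{n+3}$ by \eqref{supp}. For $|X-X_0|\le y_0/2$, \eqref{poly} gives
$$
|w(X)-w(X_0)|^2\le\frac{|\omega(X)-\omega(X_0)|}\lambda\le Cy_0^{-2n-7}|X-X_0| .
$$
So $\psi_\sigma\ge d/2$ in a ball of radius $cd^2y_0^{2n+7}$ centered at $X_0$, and
$$
\int\psi_\sigma^k\,d\mu\ge cV_0^2\,d^{\,k+2n+2}\,y_0^{M_0}.
$$
Comparing with \eqref{up} and taking the supremum over $X_0$, we conclude that
$$
H(\sigma+d)\le Cd^{-C}H(\sigma)^2 .
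$$

Thus the numbers $H_j=H(\frac12-2^{-j-1})$, $j\ge0$, satisfy $H_{j+1}\le B^{j+1}H_j^2$ for a constant $B>1$. By \eqref{supp}, $H_0\le(\lambda/c_0)^{1/(n+3)}$. We fix $\lambda=\lambda(n,s,\alpha)$ so small that this bound is at most $B^{-2}$. By induction $H_j\le B^{-j-2}$, and hence $\psi_{1/2}\equiv0$. Letting $\delta\to0$, we have shown that
\begin{equation}\label{slope}
\nu_n(x,y)\ge\alpha+\lambda\Big(\frac12-|x|^2-\Lambda x_n\Big)_+^2\quad\text{in }\cH ,
\end{equation}
where $\lambda$ and $\Lambda$ depend only on $n$, $s$ and $\alpha$.

For $R>0$, the function $u(R\,\cdot)$ is a monotone solution with nonlinearity $R^{2s}f$. Its unit field is $\nu(R\,\cdot)$, so it has the same $\alpha$. We apply \eqref{slope} to this solution at the point $X/R$ and let $R\to\infty$. This gives $\nu_n(X)\ge\alpha+\lambda/4$ for every $X\in\cH$, contrary to the definition of $\alpha$. Theorem \ref{thm-main} is proved.
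\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A solution as in (i) is continuous up to the boundary by \cite[Theorem 1.2]{CGW}, and monotone by \cite[Theorem 1.1]{CGW}. A bounded solution is monotone for every locally Lipschitz $f$ by \cite{BGQ}. So (i) and (ii) follow from Theorem \ref{thm-main}.

If (iii) failed, then, since $u$ is one-dimensional and monotone, $f(u)$ would have a fixed sign and satisfy $|f(u)|\ge c$ for large $x_n$. Test \eqref{main} with $\chi(x/R)$, where $0\le\chi\in C_c^\infty(\R^n_+)$ and $\chi\not\equiv0$. As $|(-\Delta)^s\chi|\le C(1+|x|)^{-n-2s}$, we would get, for large $R$,
$$
c\le C\int_{\R^n}\frac{u(x)\,dx}{(R+|x|)^{n+2s}} .
$$
The right hand side tends to $0$ as $R\to\infty$, a contradiction.
\end{proof}

\section{The local problem}

For $s=1$ no corrector is available, but the sign of $f$ bounds $\partial_\nu\log g$ from one side. We also need an estimate of Cabr\'e, Figalli, Ros-Oton and Serra, which holds in all dimensions.

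\begin{lemma}[{\cite[Proposition 2.5]{CFRS}}]\label{lem-cfrs}
Let $u\in C^2(B_1)$ be a stable solution of $-\Delta u=f(u)$, with $f\ge0$ locally Lipschitz. Then $\|\nabla u\|_{L^2(B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Assume $u\not\equiv0$. Here constants may depend on $u$. By elliptic regularity, the strong maximum principle and the Hopf lemma, $u\in C^2(\overline{\R^n_+})$ and $\partial_nu>0$ in $\overline{\R^n_+}$. In particular $u$ is stable. Put
$$
g=|\nabla u|,\qquad\nu=\nabla u/g,\qquad d\mu=g^2dx .
$$
Then $\nu_n=1$ on $\partial\R^n_+$. The relations \eqref{tang}, \eqref{jacobi} and \eqref{stab} hold, with the same proofs, for Lipschitz functions with compact support in $\R^n_+$. Since $\partial_\nu g+g\dv\nu=\Delta u\le0$, \eqref{tang} gives $\partial_n\log g\le\partial_\nu\nu_n-\nu_n\dv\nu$. Hence
\begin{equation}\label{sign}
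\int\partial_n\varphi\,d\mu\ge-C\int\varphi\big(|\nabla\nu_n|+\nu_n|\nabla\nu|\big)d\mu
\end{equation}
for all such functions $\varphi\ge0$.

Suppose that $\alpha=\inf\nu_n<1$, and let $\phi_0=(\frac{1+\alpha}2-\nu_n)_+$. This function vanishes in a neighborhood of $\partial\R^n_+$.

\medskip
\emph{Step 1.} We show that, for some $D\ge1$,
\begin{equation}\label{growth}
\int\phi_0^2(1+|x|)^{-D}d\mu<\infty .
\end{equation}

Let $A(x)$ be the average of $u$ over $B_{x_n/2}(x)$. As $u\ge0$ is superharmonic, $A(x)\le Cu$ in $B_{x_n/4}(x)$. So $A(x)\le CA(\bar x)$ whenever $|x-\bar x|\le x_n/8$. Joining $x$ to $e_n$ by a chain of such steps, we get $A(x)\le C\big((1+|x|)^2/x_n\big)^C$. By Lemma \ref{lem-cfrs} and a Whitney covering, there are $\ell\ge2$ and $D_0$ such that
\begin{equation}\label{interior}
\int_{B_R\cap\R^n_+}x_n^{2\ell-2}\,d\mu\le CR^{D_0}\qquad\text{for }R\ge1 .
\end{equation}

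Let $\zeta=\min\{1,(R+1-|x|)_+\}$ and $\xi=\phi_0\zeta^\ell$. Taking $\varphi=\xi^2/x_n$ in \eqref{sign} and using \eqref{stab}, we get the first inequality below. Taking $\varphi=\phi_0\zeta^{2\ell}$ in \eqref{jacobi}, we get the second:
$$
\int\frac{\xi^2}{x_n^2}\,d\mu\le C\int|\nabla\xi|^2d\mu\le C\int\phi_0^2\zeta^{2\ell-2}d\mu .
$$
Now $\zeta^{2\ell-2}\le\varepsilon\zeta^{2\ell}x_n^{-2}+C_\varepsilon x_n^{2\ell-2}\one_{B_{R+1}}$. For small $\varepsilon$ the first term is absorbed, and \eqref{interior} gives $\int_{B_R\cap\R^n_+}\phi_0^2\,d\mu\le CR^{D_0+2}$. This implies \eqref{growth}.

\medskip
\emph{Step 2.} Let $k=2D+2$, $0<\varepsilon<1$ and $0<\delta<(1-\alpha)/2$. Put
$$
\phi=(\alpha+\delta-\nu_n)_+,\qquad G=x_n+\varepsilon(1+|x|),\qquad Z=kG\,\frac{\nabla\phi}\phi\ \text{ in }\{\phi>0\}.
$$
Then $\phi\le\min\{\delta,\phi_0\}$. The measure $\phi^kG^{-D-2}d\mu$ is nonzero by the definition of $\alpha$, and finite by \eqref{growth}. Denote averages with respect to it by $\langle\cdot\rangle$. Let $\chi_R$ be a standard cut-off function between $B_R$ and $B_{2R}$. Then $G|\nabla\chi_R|$ is bounded and tends to $0$ pointwise as $R\to\infty$.

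Take $\varphi=k\phi^{k-1}G^{-D}\chi_R^2$ in \eqref{jacobi}. By Young's inequality $\langle|Z|^2\rangle<\infty$, and letting $R\to\infty$ gives
$$
\frac{k-1}k\langle|Z|^2\rangle+k\Big\langle\frac{G^2\nu_n|\nabla\nu|^2}\phi\Big\rangle=D\langle Z\cdot\nabla G\rangle .
$$
As $|\nabla G|\le1+\varepsilon$ and $\phi\le\delta$, it follows that
$$
\langle|Z|^2\rangle^{1/2}\le\frac{kD(1+\varepsilon)}{k-1},\qquad\big\langle G^2\big(|\nabla\nu_n|^2+\nu_n^2|\nabla\nu|^2\big)\big\rangle\le C\delta ,
$$
with $C$ independent of $\varepsilon$ and $\delta$.

Next take $\varphi=\phi^kG^{-D-1}\chi_R$ in \eqref{sign} and let $R\to\infty$. Since $\partial_nG\ge1$,
$$
\langle Z\cdot e_n\rangle\ge D+1-C\sqrt\delta .
$$
Letting $\varepsilon,\delta\to0$, we arrive at
$$
D+1\le\frac{kD}{k-1}=(D+1)\frac{2D}{2D+1},
$$
which is absurd. Hence $\nu_n\equiv1$, and Theorem \ref{thm-local} is proved.
\end{proof}

\begin{thebibliography}{99}

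\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, in \emph{European Congress of Mathematics}, Eur. Math. Soc., Z\"urich, 2005, 3--22.

\bibitem{AM} G. Alberti and A. Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, \emph{Geom. Funct. Anal.} 26 (2016), 1--66.

\bibitem{BDGQ1} B. Barrios, L. Del Pezzo, J. Garc\'ia-Meli\'an and A. Quaas, Monotonicity of solutions for some nonlocal elliptic problems in half-spaces, \emph{Calc. Var. Partial Differential Equations} 56 (2017), Art. 39.

\bibitem{BDGQ2} B. Barrios, L. Del Pezzo, J. Garc\'ia-Meli\'an and A. Quaas, Symmetry results in the half-space for a semi-linear fractional Laplace equation, \emph{Ann. Mat. Pura Appl.} 197 (2018), 1385--1416.

\bibitem{BGQ} B. Barrios, J. Garc\'ia-Meli\'an and A. Quaas, A note on the monotonicity of solutions for fractional equations in half-spaces, \emph{Proc. Amer. Math. Soc.} 147 (2019), 3011--3019.

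\bibitem{BCN1} H. Berestycki, L. Caffarelli and L. Nirenberg, Symmetry for elliptic equations in a half space, in \emph{Boundary Value Problems for Partial Differential Equations and Applications}, Masson, Paris, 1993, 27--42.

\bibitem{BCN2} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 25 (1997), 69--94.

\bibitem{BF} N. Beuvin and A. Farina, One-dimensional symmetry results for semilinear equations and inequalities on half-spaces, arXiv:2509.08431.

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche, \emph{Arch. Rational Mech. Anal.} 32 (1969), 255--267.

\bibitem{CC} X. Cabr\'e and M. Cozzi, A gradient estimate for nonlocal minimal graphs, \emph{Duke Math. J.} 168 (2019), 775--848.

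\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, \emph{Acta Math.} 224 (2020), 187--252.

\bibitem{CS} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional Laplacians, I: Regularity, maximum principles, and Hamiltonian estimates, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 23--53.

\bibitem{CaS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, \emph{Comm. Partial Differential Equations} 32 (2007), 1245--1260.

\bibitem{CGW} W. Chen, Y. Guo and L. Wu, Monotonicity for the fractional semi-linear problem in a half space, arXiv:2603.14627.

\bibitem{CLZ} Z. Chen, C.-S. Lin and W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, \emph{J. Funct. Anal.} 266 (2014), 1088--1105.

\bibitem{DSV} S. Dipierro, N. Soave and E. Valdinoci, On fractional elliptic equations in Lipschitz sets and epigraphs: regularity, monotonicity and rigidity results, \emph{Math. Ann.} 369 (2017), 1283--1326.

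\bibitem{DSS} L. Dupaigne, B. Sirakov and Ph. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, \emph{Int. Math. Res. Not.} (2022), 9024--9043.

\bibitem{FW} M. M. Fall and T. Weth, Monotonicity and nonexistence results for some fractional elliptic problems in the half-space, \emph{Commun. Contemp. Math.} 18 (2016), 1550012.

\bibitem{K} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, \emph{Proc. Sympos. Pure Math.} 45, Part 2 (1986), 81--89.

\bibitem{LS} Y. Li and Ph. Souplet, Liouville theorem for monotone solutions of the Lane--Emden system in a half-space, arXiv:2611.02113.

\bibitem{QX} A. Quaas and A. Xia, Liouville type theorems for nonlinear elliptic equations and systems involving fractional Laplacian in the half space, \emph{Calc. Var. Partial Differential Equations} 52 (2015), 641--659.

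\bibitem{S} L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, \emph{Comm. Pure Appl. Math.} 60 (2007), 67--112.

\bibitem{SV} Y. Sire and E. Valdinoci, Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result, \emph{J. Funct. Anal.} 256 (2009), 1842--1864.

\bibitem{SZ} P. Sternberg and K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, \emph{Arch. Rational Mech. Anal.} 141 (1998), 375--400.

\bibitem{TX} J. Tan and J. Xiong, A Harnack inequality for fractional Laplace equations with lower order terms, \emph{Discrete Contin. Dyn. Syst.} 31 (2011), 975--983.

\end{thebibliography}

\end{document}
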